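# Exotic rotations of the standard ℝ⁴

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct an exotic plane in ℝ⁴ all of whose cyclic branched covers are diffeomorphic to ℝ⁴. This answers a question of Gompf. We also show that every nontrivial finite subgroup of SO(4) has a smooth action on the standard ℝ⁴ that is topologically, but not smoothly, conjugate to its linear action. A rotation of any finite order has continuum many such exotic forms, and the quotient can be an exotic ℝ⁴.

## 1. Introduction

Throughout, ℝ⁴ has its standard smooth structure. An *exotic plane* is a smooth, properly embedded plane P ⊂ ℝ⁴ such that (ℝ⁴, P) is homeomorphic but not diffeomorphic to (ℝ⁴, ℝ²). Its n-fold cyclic branched cover Σₙ(P) is homeomorphic to ℝ⁴.

### Previous results

The first exotic planes are due to Freedman and Gompf, and Gompf [G25] constructed uncountably many. The original way to detect one is to show that Σ₂(P) is an exotic ℝ⁴. Gompf asked whether Σ₂(P) can instead be standard [G25, Problem 6.3]. Teng [Te] detected an exotic plane with Khovanov homology, without using its branched cover. Eli [Eli] then showed that this cover is also exotic, and recorded Gompf's question as open.

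The question is one about group actions: a positive answer gives a smooth involution of ℝ⁴ that is topologically but not smoothly a rotation. Three related kinds of action were known.

- Giffen [Gi] and Gordon [Go] found nonlinear cyclic actions on S⁴, and hence on ℝ⁴. These are already topologically nonlinear.
- Exotic ℝ⁴'s carry many topologically linear actions [G18, G25].
- Various closed 4-manifolds carry exotic actions [FS, FSS, Mi, HKM].

I know of no earlier finite group action on the standard ℝ⁴ that is topologically linear and smoothly nonlinear.

### New results

**Theorem A.** *Let E be a set of integers ≥ 2, possibly empty, that contains every divisor ≥ 2 of each of its members. There is an exotic plane P_E ⊂ ℝ⁴ such that, for all n ≥ 2,*

*Σₙ(P_E) is diffeomorphic to ℝ⁴ if and only if n ∉ E.*

*Moreover, ℝ⁴ − P_E is not diffeomorphic to S¹ × ℝ³.*

The case E = ∅ answers Gompf's question for all cyclic covers at once. Letting E range over sets of odd primes gives continuum many exotic planes with standard double branched cover.

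**Theorem B.** *Every nontrivial finite subgroup G ⊂ SO(4) has a smooth action on ℝ⁴ that is topologically conjugate to the given linear action and is not smoothly conjugate to any linear action. If G does not act freely on S³, there are continuum many such actions, no two smoothly conjugate.*

For groups acting freely on S³, such as {±1}, we prove existence only.

**Theorem C.**

1. *There is an exotic ℝ⁴ that is, for every n ≥ 2, the quotient of the standard ℝ⁴ by a smooth ℤ/n-action topologically conjugate to a rotation.*
2. *There is an exotic S¹ × ℝ³ whose connected n-fold cover is diffeomorphic to S¹ × ℝ³ for every n ≥ 2.*

Every compact part of these examples embeds in the corresponding standard model. Exotic 4-spheres, with companion work on knotted 2-spheres, have very recently been announced (see [Ve]). I have not consulted those preprints, and nothing here depends on them.

### The idea

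The attaching circle of an exotic 2-handle bounds immersed disks but need not bound an embedded one. We arrange that every double point loop of such a disk winds once around a fixed circle. In the n-fold cyclic cover, each lift of the disk is then embedded and meets only the neighbouring lifts.

To avoid those remaining intersections, we first insert two surface stages. They give four disjoint families of immersed disks, any one of which would produce a smooth core if it were embedded. In the cover we use different families on neighbouring sheets. This gives disjoint smooth cores upstairs, chosen non-equivariantly. Downstairs, the whole construction stays inside a manifold where Seiberg–Witten theory detects exoticness.

The framework of stacked blocks comes from Casson [Ca], Freedman–Quinn [FQ], and Eli's generalized Casson handles [Eli]. The symplectic obstruction follows Kronheimer–Mrowka [KM04], Gadgil [Gad] and Eli. The use of blow-ups goes back to Bižaca–Gompf [BG]. The new step is Proposition 4.3.

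## 2. Tools

Manifolds are smooth and oriented, and corners are rounded. Embeddings are smooth unless called topological. Write h = D² × D² for the 2-handle, ∂₋h = S¹ × D² for its attaching region, and c = D² × 0 for its core. We freely adjust embedded handles in a collar so that the attaching region is a prescribed tubular neighbourhood of the framed attaching circle.

A *collar* on a solid torus τ is a manifold containing τ and diffeomorphic to τ × [0,1], with τ identified with τ × 0. A *topological collar* is defined in the same way using a homeomorphism. Gluing a collar to a manifold Q along τ ⊂ ∂Q gives Q again, by an identification that is the identity away from τ and the collar.

### Elementary facts

See [Ca], [FQ, Chapter 1], and, for tubes, [Boy].

**(E1)** Homotopy implies isotopy for graphs in a 4-manifold. Hence a null-homotopic 1-handlebody in the interior of a 4-manifold lies in a smooth ball. Since π₁(h − c) is generated by a meridian, the result of r finger moves on c is unique up to isotopy. So is the result of adding r orientable tubes to c.

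**(E2)** An immersed disk in h that agrees with c near the boundary, and whose double points have signed count zero, is regularly homotopic to c. The finger moves in such a homotopy can be done before the Whitney moves. So the two disks become ambiently isotopic after finger moves on each.

**(E3)** Call a pair (X, L) *free* if X is B⁴ with r 1-handles and L ⊂ ∂X is an r-component link whose j-th component meets the j-th belt sphere once and misses the others. Framings play no part in this definition. By the light bulb trick, any two such links in X are isotopic. Hence X is a boundary sum of collars on tubular neighbourhoods of the components of L.

### Quoted theorems

**(F)** Every Casson handle is homeomorphic, rel attaching region, to an open 2-handle [Fr].

**(Q)** A smooth manifold homeomorphic to an open 2-handle, by a homeomorphism that is a diffeomorphism near the boundary, contains a smooth Casson handle with the same framed attaching circle [Qu, §2.2]; see also [G05].

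**(S1)** If Y is a closed irreducible 3-manifold with b₁(Y) > 0, then Y × [−1,1] has a symplectic form with both boundary components weakly convex. This combines Gabai's taut foliations [Gab] with Eliashberg–Thurston [ET], as extended to foliations of low regularity in [Bow, KR].

**(S2)** Weinstein 1- and 2-handles can be attached to a weakly convex boundary, keeping it weakly convex [EH]. For every framed knot in such a boundary, there is a Casson handle whose finite towers can all be attached along that framed knot in this way [G98, proof of Theorem 3.1].

**(S3)** Every weakly convex boundary component can be capped off symplectically [El, Et]. The cap can be taken to have b⁺ > 0, by first attaching a Weinstein handle along a local Legendrian knot with tb ≥ 2.

**(S4)** A closed symplectic 4-manifold cannot be split along S³ or a lens space into two pieces that both have b⁺ > 0. Such a splitting along a 3-manifold of positive scalar curvature forces the Seiberg–Witten invariants to vanish [Wi, KM07], contradicting [Ta].

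### Recognizing the standard models

The following is Brown's argument [Br], with extra structure.

**Lemma 2.1.** *Let 𝔼 be one of these models:*

- *smooth ℝ⁴;*
- *the pair (ℝ⁴, ℝ²), smooth or topological;*
- *topological ℝ⁴ with an orthogonal action of a finite group.*

*Let M be a manifold with the same kind of structure. If every compact subset of M lies in an open subset isomorphic to 𝔼, then M is isomorphic to 𝔼.*

*Proof.* All maps below respect the structure, as radial maps do. Let B_r be the open ball of radius r.

Let e: 𝔼 → 𝔼 be an open embedding and let A and L be compact. We claim there is an open embedding that agrees with e on A and whose image contains L. After a translation, e(0) = 0. Choose ε with B_{2ε} ⊂ e(𝔼), and a compactly supported radial automorphism s with es(A) ⊂ B_ε. Extend ŝ = ese⁻¹ by the identity. Choose a radial automorphism ρ that fixes B_ε pointwise and has ρ(B_{2ε}) ⊃ ŝ(L). Then ŝ⁻¹ρes has the required properties.

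Now exhaust M by compact sets L_j. Suppose e_j: 𝔼 → M is an open embedding with L_j ⊂ e_j(B_{r_j}). Shrink it radially outside B_{r_j} so that its image is relatively compact. This image and L_{j+1} lie in a copy of 𝔼. The claim gives e_{j+1}, agreeing with e_j on B_{r_j}, and r_{j+1} ≥ r_j + 1 with L_{j+1} ⊂ e_{j+1}(B_{r_{j+1}}). The maps e_j converge to an isomorphism. ∎

## 3. Blocks

A *block* is a compact 4-manifold T with ∂₋h ⊂ ∂T, together with a framed link of *tips* in ∂T − ∂₋h, such that attaching 2-handles along the tips gives h rel ∂₋h. We regard T as a subset of h. We use three standard kinds [Ca, FQ].

**Surface blocks.** Let S be c with r ≥ 1 trivial tubes added, and let T be a regular neighbourhood of ∂₋h ∪ S. The tips are push-offs of the standard symplectic basis α_j, β_j, and their handles are thickened compressing disks.

Compressing S along all the α-disks gives a disk, and so does compressing along all the β-disks. Therefore:

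> (∗) The union of T with the α-handles alone, or with the β-handles alone, contains a smooth disk bounded by the attaching circle.

More precisely, T with the α-handles is h with r 1-handles. The curve β_j runs once over the j-th of these and over no other. The same holds with α and β exchanged.

**Finger blocks.** Let F be obtained from c by r ≥ 1 finger moves, and let T be a regular neighbourhood of ∂₋h ∪ F. The j-th finger contributes two tips: its Whitney circle ω_j and an accessory circle a_j.

The union of T with the ω-handles is a regular neighbourhood of ∂₋h, c and the arcs guiding the fingers. So it is h with r 1-handles. The circle a_j runs once over the j-th 1-handle and over no other. In this union, both double point loops of the j-th finger are freely homotopic to a_j, up to orientation.

**Casson blocks.** These are the finite towers formed by the first m stages of a Casson handle, with their usual tips. Call a Casson block T *solid* if there is a topological embedding h → T that is the identity near ∂₋h. By (F) and compactness, all sufficiently tall towers in a given Casson handle are solid.

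**Lemma 3.1.** *Each of these blocks, with its tips, is free. If (X, L) is free and a free block is attached along each component of L, then the result is free with respect to the new tips.*

*Proof.* For the second statement, (E3) shows that the result is the boundary sum of the attached blocks.

For the first, suppose T is a self-plumbed disk bundle over a surface, and the tips are push-offs of curves on that surface. A proper arc in the surface that misses the double points gives a proper 3-ball in T. It suffices to find disjoint arcs, dual to the tip curves, whose 3-balls cut T into a 4-ball.

For S, use the usual arcs dual to the α_j and β_j. For a one-stage Casson block, cut off one preimage of each double point.

For F, let p and q be the double points of one finger, with preimages p₁, q₁ on one sheet and p₂, q₂ on the other. The Whitney circle follows arcs q₁p₁ and p₂q₂, and the accessory circle follows an arc p₁p₂. These form an embedded path, and the paths of different fingers are disjoint. Use two nested arcs, one cutting off q₁ and the other cutting off the arc q₁p₁.

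In the last two cases, what remains is a plumbing of disks along a tree, which is a ball. Taller Casson blocks are free by the second statement. ∎

**Lemma 3.2.** *Let g: h → Z be a topological embedding into a smooth 4-manifold, and suppose g is a smooth embedding near ∂₋h. Choose a kind of block: surface, finger, or solid Casson. Then there are a block T of that kind and a topological embedding g′: h → g(h) that equals g near ∂₋h and is a smooth embedding near T.*

*Proof.* By (Q), g(h) contains a Casson handle with the same framed attaching circle. Let T_m be its m-stage tower. Applying (F) to the Casson handles on the tips of T_m gives a topological embedding g_m: h → g(h) that is smooth near T_m and equals g near ∂₋h. Taking m large settles the solid Casson case.

For the finger case, let Λ ⊂ h be the union of the cocores of the handles on the tips of T₁. Add local kinks to the immersed core of T₁ until its signed double point count is zero. By (E1) and (E2), finger moves make this disk ambiently isotopic in h to the standard disk F, for some r. The guiding arcs can be chosen to miss Λ, so the new disk misses Λ. Pushing radially away from Λ moves it into T₁.

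Precomposing g₁ with these isotopies gives an embedding that is smooth near ∂₋h ∪ F. Choose the regular neighbourhood T inside this smooth region. Restrict the embedding to T together with its tip handles, which is a copy of h.

For the surface case, modify F at each finger. Remove small disks around the two double points from one sheet, and join the new boundary circles by a tube following the Whitney arc on the other sheet. This gives an embedded oriented surface S′ arbitrarily close to F. Compressing S′ along the Whitney disks performs the Whitney moves. So, up to isotopy, S′ is c with r tubes added. By (E1) it is isotopic to the standard surface S, and we conclude as before. ∎

## 4. The construction

A *piece* is a compact connected 4-manifold W with a parametrized solid torus τ ⊂ ∂W and a framed link of *tips* in ∂W − τ, such that

A(W) := W ∪ (2-handles along the tips)

is a collar on τ. It has a homomorphism

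φ: π₁W → π₁A(W) = π₁τ = ℤ.

A superscript (n) denotes the n-fold cyclic cover defined by φ. Attaching a block to each tip of a piece gives a new piece with the same A(W).

For f ∈ ℤ, let Q_f be a 2-handle attached along τ with framing f. Equivalently, Q_f is B⁴, with τ identified with a neighbourhood of an f-framed unknot in its boundary. Note that A(W) ∪ Q_f is a 4-ball.

Say that a compact set is *enclosed* in a 4-manifold if it lies in a compact codimension-zero submanifold of the interior whose boundary is S³ or a lens space.

**Theorem 4.1.** *There are pieces W₀ ⊂ W₁ ⊂ ⋯ with the same τ and compatible homomorphisms φ, a compact set K ⊂ int W₀, and an integer f, such that for every k:*

1. *W_k is contained in a collar on τ.*
2. *There is a topological collar V on τ with W_k ⊂ V ⊂ W_{k+1}.*
3. *For each n ≥ 2 there is a smooth collar Vₙ on τ⁽ⁿ⁾ with W_k⁽ⁿ⁾ ⊂ Vₙ ⊂ W_{k+1}⁽ⁿ⁾.*
4. *W_k ∪ Q₀ is a 1-handlebody.*
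5. *K is not enclosed in W_k ∪ Q_f, even after blowing up finitely many points of Q_f.*

Here blowing up means connected sum with $\overline{\mathbb{CP}}^2$. Properties (1) and (2) lift to all the cyclic covers.

Fix for the moment an integer f and a smooth 4-manifold Z. A *realization* of a piece W is a topological embedding

g: A(W) ∪ Q_f → Z

that is a smooth embedding near W ∪ Q_f. Call W *good* if W ∪ Q₀, with the tips of W, is free.

### The first piece

**Proposition 4.2.** *There are a good piece W₀, a compact set K ⊂ int W₀, an integer f, and a realization g₀ of W₀ in an open 4-manifold Z, with the following property. The set g₀(K) is not enclosed in any blow-up of Z at finitely many points outside g₀(K).*

*Proof.* Let J be a nontrivial slice knot and X the exterior of a slice disk, so that B⁴ = X ∪ h. Let T ⊂ h be the genus one surface block, with tips α and β. Put W₀ = X ∪ T. Let τ be a neighbourhood of β, with the framing of β, and let α be the only tip.

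Attaching the α-handle to W₀ gives B⁴ with one 1-handle, over which β runs once. By (E3) this is a collar on τ, so W₀ is a piece. The same argument with α and β exchanged shows that W₀ is good.

The boundary Y = ∂W₀ is the union of the exterior of J and (punctured torus) × S¹. Both parts are irreducible with incompressible boundary, so Y is irreducible. It contains a nonseparating torus, so b₁(Y) > 0.

Write W₀ = K ∪ (Y × [−1,1]), where the second set is a boundary collar. Give this collar the symplectic form of (S1). Along Y × 1, attach a Weinstein 2-handle to a Legendrian representative of β. This handle is Q_f for some integer f. By (S2), also attach a solid Casson block T′ along α symplectically.

Let Z be W₀ ∪ Q_f ∪ T′ with an open collar added. Since T′ is solid, the inclusion of W₀ ∪ Q_f extends to a realization g₀.

By (S3) there is a closed symplectic manifold

Ẑ = Z₋ ∪ (Y × [−1,1]) ∪ Q_f ∪ T′ ∪ Z₊

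with b⁺(Z₋) > 0 and b⁺(Z₊) > 0. It contains Z − int K.

Suppose Ω encloses K in a blow-up of Z. Enlarging Ω slightly, assume K ⊂ int Ω. Then ∂Ω lies in the corresponding blow-up of Ẑ, which is symplectic. It separates Z₋ from a slightly shrunken copy of Z₊. This contradicts (S4). ∎

### The inductive step

From now on f and Z are those of Proposition 4.2.

**Proposition 4.3.** *Let W be a good piece with a realization g, and let K ⊂ int W be compact. There is a good piece W⁺ ⊃ W, with the same τ and compatible φ, such that:*

- *(a) W⁺ has a realization that agrees with g on K;*
- *(b) a topological collar on τ lies between W and W⁺;*
- *(c) for each n ≥ 2, a smooth collar on τ⁽ⁿ⁾ lies between W⁽ⁿ⁾ and (W⁺)⁽ⁿ⁾.*

*Proof.*

**Step 1: three rounds of blocks.** Attach surface blocks to all tips of W, and then attach surface blocks to all the new tips. Call the result W′. Attach finger blocks to all tips of W′ to get W″.

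At each round, choose the blocks by applying Lemma 3.2 to the restriction of the current realization to each handle. This gives a realization g″ of W″ that agrees with g on K. By Lemma 3.1, W″ is good. Also A(W″) = A(W′) = A(W).

**Step 2: changing the accessory tips.** Number all the fingers, so that the tips of W″ are the circles ω_j and a_j. Put

A° = W″ ∪ (ω-handles).

Then A° is A(W′) with one 1-handle for each finger.

Take disjoint 0-framed parallel copies t_j of the core of τ, on the boundary of a slightly larger solid torus. Band-sum a_j with t_j to get a circle a_j′. Choose the bands disjointly in ∂A°, outside the larger solid torus, missing the belt spheres of the 1-handles. By general position they also miss the ω-handles, so a_j′ ⊂ ∂W″. The circle a_j′ still meets the j-th belt sphere once and misses the others.

The manifold B° = A° ∪ Q_f is a 4-ball with these 1-handles attached. By (E3), the links {a_j} and {a_j′} are isotopic in ∂B°. Frame the a_j′ by transporting the framings of the a_j along such an isotopy.

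Let U be the manifold W″ with the tips ω_j and a_j′. We verify four facts.

*U is a piece.* The handles on the a_j′ cancel the 1-handles of A°, away from τ. So A(U) is diffeomorphic to A(W′) rel τ.

*The homomorphism φ_U extends φ_{W′}, and takes the value ±1 on every double point loop of the finger disks.* The first assertion holds because τ ⊂ A(W′) ⊂ A(U) are homotopy equivalences. For the second, a_j′ bounds a disk in A(U), so φ_U(a_j) = ±φ_U(t_j) = ±1. In A°, each double point loop of the j-th finger is homotopic to a_j up to orientation.

*U is good.* In ∂(W″ ∪ Q₀), the t_j bound disjoint disks parallel to the core of Q₀. So the new and old links of tips are isotopic there as unframed links.

*U has a realization that agrees with g on K.* Shrink B° into itself, off a thin collar of its boundary. Use that collar for the trace of the isotopy from {a_j′} to {a_j}. This defines a smooth embedding

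e: B° ∪ (a′-handles) → B° ∪ (a-handles),

that is, e: A(U) ∪ Q_f → A(W″) ∪ Q_f. If the collar is thin enough, e fixes K and maps W″ ∪ Q_f into the open set on which g″ is smooth. Then g″e is the required realization.

**Step 3: a smooth collar in U⁽ⁿ⁾.** Fix n ≥ 2. Since φ_U extends φ_{W′}, the manifold W′⁽ⁿ⁾ lies in both U⁽ⁿ⁾ and A(W)⁽ⁿ⁾.

Let η be one of the handles attached to W in A(W). Each handle ζ attached to W′ inside η has one of four *types*: αα, αβ, βα or ββ. The type records which kind of tip was used at each of the two surface stages. Applying (∗) twice gives:

> (∗∗) The union of W′ ∩ η with the handles in η of any one type contains a smooth disk bounded by the attaching circle of η.

Any such disk lies in the ball η, so it induces the same framing on the attaching circle as the core of η does.

Label the lifts of η as η_i, for i ∈ ℤ/n, so that the generating deck transformation sends η_i to η_{i+1}. Let ζ_i be the lift of ζ in η_i.

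Let F_ζ ⊂ U be the finger disk bounded by the attaching circle of ζ. Let F_{ζ,i} ⊂ U⁽ⁿ⁾ be its lift bounded by the attaching circle of ζ_i. By Step 2, every double point of F_ζ lifts to intersections between F_{ζ,i} and F_{ζ,i±1}. Therefore:

- each F_{ζ,i} is embedded, because n ≥ 2;
- distinct disks F_{ζ,i} and F_{ζ′,i′} are disjoint unless ζ = ζ′ and i′ = i ± 1.

These disks meet W′⁽ⁿ⁾ only in their boundaries. They induce the same framings as the cores of the ζ_i, because F_ζ is regularly homotopic to the core of ζ.

Assign a type to each i ∈ ℤ/n so that i and i + 1 always get different types. Three types suffice for this. Call (ζ, i) *selected* if ζ has the type assigned to i. The selected disks F_{ζ,i} are embedded and pairwise disjoint. Thickening them gives an embedding

W′⁽ⁿ⁾ ∪ (selected handles ζ_i) → U⁽ⁿ⁾

that is the identity on W′⁽ⁿ⁾.

By (∗∗), the domain of this embedding contains a correctly framed disk in every η_i. The union of W⁽ⁿ⁾ with thickenings of these disks is diffeomorphic to A(W)⁽ⁿ⁾ rel τ⁽ⁿ⁾. Its image is a smooth collar on τ⁽ⁿ⁾ lying between W⁽ⁿ⁾ and U⁽ⁿ⁾.

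**Step 4: solid blocks.** Use Lemma 3.2 to attach solid Casson blocks to all tips of U. Call the result W⁺. It is good by Lemma 3.1, and (a) holds by construction. The union of U with the topological handles inside the solid blocks is homeomorphic to A(U) rel τ, which gives (b). Step 3 gives (c). ∎

*Proof of Theorem 4.1.* Start with Proposition 4.2 and apply Proposition 4.3 repeatedly. Property (1) holds because W_k is a piece, and (4) because it is good. Properties (2) and (3) are (b) and (c). The k-th realization embeds W_k ∪ Q_f smoothly in Z and agrees with g₀ on K. So (5) follows from Proposition 4.2. ∎

## 5. Proofs of the main theorems

Fix W_k, K and f as in Theorem 4.1. The numbers (1)–(5) below refer to that theorem.

### Implants

Let Q be a compact 4-manifold with a finite or countable family of disjoint solid tori τ_i ⊂ ∂Q. Suppose each τ_i is identified with τ^{(n_i)} for some n_i ≥ 1.

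A *finite stage* is obtained by choosing k and gluing W_k^{(n_i)} to Q along finitely many of the τ_i. The union M of the interiors of all finite stages is a smooth open 4-manifold. Every compact subset of M lies in the interior of a finite stage. We say that M has an *implant of degree n_i* along τ_i. An implant of degree one is specified by a framed oriented knot in ∂Q.

Property (1) lets us *discard* implants. Enlarge each unwanted W_k^{(n_i)} to a collar and absorb that collar into Q. This embeds the finite stage in the finite stage without those implants, by a map that is the identity away from them.

Let D ⊂ B⁴ be the standard disk. If Q = B⁴ and the tori miss ∂D, put P = int D ⊂ M.

**Lemma 5.1.** *Let M be obtained from B⁴ by implants.*

- *(a) M is homeomorphic to ℝ⁴. If the tori miss ∂D, then (M, P) is homeomorphic to (ℝ⁴, ℝ²). If a finite group G ⊂ SO(4) permutes the implants, with stabilizers acting by deck transformations, then M is G-homeomorphic to ℝ⁴ with its linear action.*
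- *(b) If every implant has degree at least 2, then M is diffeomorphic to ℝ⁴. If also the tori miss ∂D, then (M, P) is diffeomorphic to (ℝ⁴, ℝ²).*
- *(c) If some implant has degree one and lies along an unknot with framing f′ ≤ f, then M is not diffeomorphic to ℝ⁴.*

*Proof.* (a) By (2), each finite stage lies in a subset of a later stage consisting of B⁴ with finitely many topological collars attached. This subset is homeomorphic to B⁴, compatibly with D. In the equivariant case, use a G-invariant finite family of tori. The product structures on the collars are lifted from V, so the homeomorphism can be made equivariant. Now apply Lemma 2.1.

(b) Use the same argument with the smooth collars of (3).

(c) Suppose M is diffeomorphic to ℝ⁴. Then the copy of K in the given implant lies in a smooth ball in some finite stage. After discarding the other implants, K is enclosed in W_k ∪ Q_{f′}. Blowing up f − f′ points on the core of Q_f shows that Q_{f′} embeds rel τ in a blow-up of Q_f. This contradicts (5). ∎

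The d-fold branched cover of (M, P) is again obtained from B⁴ by implants, according to this rule:

> (†) An implant of degree n, along a curve having linking number N with ∂D, lifts to implants of degree nd / gcd(d, N).

Indeed, by (2) each W_k⁽ⁿ⁾ lies in a topological collar on its solid torus inside M − P. So the covering over it is determined by the covering over that solid torus.

### Proof of Theorem A

**Choice of curves.** For each N ≥ 2 we need a 0-framed unknot γ_N ⊂ S³ − ∂D with linking number N, whose lifts to the N-fold branched cover are unknots with lifted framing at most f.

Start with the (N,1) torus knot braided about ∂D. It is unknotted. Its preimage is the (N,N) torus link, whose components are unknotted.

Next let w be a curve that forms a Whitehead link with ∂D. Its preimage is a closed chain of N unknots w_i, with ∑_{i≠0} lk(w₀, w_i) = ±2. The lift of the 0-framing of w is −∑_{i≠0} lk(w₀, w_i). Choose the sign of the clasp so that this framing is −2.

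Form the connected sum of the torus knot with m copies of w, along spheres that meet ∂D in two points. The result is an unknot with linking number N. Each lift is a connected sum of unknots, and its framing has decreased by 2m. For large m this is the required γ_N. Let γ₁ be a 0-framed meridian of ∂D.

**The plane.** Place the curves γ_N, for N ∈ E ∪ {1}, in disjoint balls along ∂D. Let M have an implant of degree one along each. By Lemma 5.1(a), the pair (M, P) is topologically standard.

The curves form a 0-framed unlink. So each finite stage is a boundary sum of copies of W_k ∪ Q₀, and by (4) it is a 1-handlebody. Since M is simply connected, (E1) shows that every compact subset of M lies in a smooth ball. By Lemma 2.1, M is diffeomorphic to ℝ⁴. Let P_E be the image of P.

**The covers.** Let n ≥ 2. If n ∉ E, then n divides no member of E ∪ {1}. By (†), every implant of Σₙ(P_E) has degree at least 2, so this cover is standard by Lemma 5.1(b). If n ∈ E, then a lift of γₙ satisfies the hypothesis of Lemma 5.1(c), so Σₙ(P_E) is exotic.

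**The complement.** Suppose M − P is diffeomorphic to S¹ × ℝ³. Then the copy of K in the implant along γ₁ lies in a smooth Ω ≅ S¹ × B³ in M − P. After discarding the other implants, Ω lies in (B⁴ − νD) ∪ W_k for some k and some thin tubular neighbourhood νD.

The manifold B⁴ − νD is a collar on the neighbourhood of γ₁, so it embeds in Q_f rel τ. Thus we may regard Ω as lying in W_k ∪ Q_f. By (2), it is null-homotopic in W_{k+1} ∪ Q_f. By (E1) it lies in a smooth ball there, contradicting (5).

So the complement of P_E is not standard. In particular P_E is exotic, including when E is empty. ∎

### Proof of Theorem C

For the first part, let M have a single implant of degree one, along an f-framed meridian of ∂D. By Lemma 5.1(a) and (c), M is an exotic ℝ⁴ and (M, P) is topologically standard. Its n-fold branched cover has a single implant, of degree n. For n ≥ 2 this cover is diffeomorphic to ℝ⁴, and the deck group gives the required action.

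For the second part, take ℝ⁴ − P_∅. It is an exotic S¹ × ℝ³ by Theorem A. By Lemma 5.1(b), for n ≥ 2 the pair consisting of Σₙ(P_∅) and the lifted plane is diffeomorphic to (ℝ⁴, ℝ²). Deleting the plane proves the claim. ∎

### Proof of Theorem B

Let C ⊂ G be a subgroup of prime order p. Suppose we are given countably many framed knots γ in the part of S³/C over which C acts freely, each with connected preimage in S³.

Isotope these knots one at a time, within that part, so that they have tubular neighbourhoods projecting to disjoint embedded solid tori in the free part of S³/G. This is possible by general position: the singular set is one-dimensional, and each new curve can be pushed off the finitely many earlier solid tori.

The preimage in S³ of the neighbourhood of γ is a copy of τ⁽ᵖ⁾. Its stabilizer in G is C, acting by deck transformations. Put implants of degree p along these solid tori and all their G-translates. The result M is a smooth G-manifold. By Lemma 5.1(a) and (b), M is diffeomorphic to ℝ⁴ and the action is topologically conjugate to the given linear one.

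The quotient M/C is obtained from B⁴/C by implants, including one of degree one along each γ. It remains to choose C and the knots.

**Case 1: G does not act freely on S³.** Some nontrivial element of G fixes a nonzero vector, so it is a rotation about a plane Π. Let C be a subgroup of prime order p of the group it generates. Then B⁴/C is a 4-ball, and Π gives the standard disk D in it.

Let E be any set of primes different from p. For each q ∈ E, take the (q,1) torus knot braided about ∂D. Frame it so negatively that its lifts to the q-fold branched cover have framing at most f. Its preimage in the original S³ is connected, since p ≠ q. Let M_E be the resulting G-manifold.

Consider the translate by g ∈ G of an implant belonging to q. There are two possibilities.

- If gCg⁻¹ = C, then g preserves Π. The translate descends to an implant of degree one in M_E/C, along a curve with linking number ±q.
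- Otherwise gCg⁻¹ ∩ C is trivial, and the translate descends to an implant of degree p.

Now let ℓ be a prime. If ℓ ∉ E, then by (†) every implant in the ℓ-fold branched cover of (M_E/C, P) has degree at least 2, so that cover is standard. If ℓ ∈ E, the cover is exotic by Lemma 5.1(c).

An equivariant diffeomorphism induces a diffeomorphism of these quotient pairs, after a C-equivariant isotopy making it orthogonal on the normal fibres of the fixed plane. So the smooth conjugacy class of the action determines E. For a linear action all the covers are standard. The nonempty sets E therefore give continuum many pairwise nonconjugate, smoothly nonlinear actions.

**Case 2: G acts freely on S³.** Let C be any subgroup of prime order. It is conjugate in SO(4) to a diagonal subgroup of U(2). The Hirzebruch–Jung resolution Q of B⁴/C is a linear plumbing of spheres with weights at most −2. Let γ ⊂ ∂Q be a meridian of an end sphere. It generates π₁(S³/C), so its preimage in S³ is connected.

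Attach a (−2)-framed 2-handle h′ to Q along γ. The result is another linear plumbing with weights at most −2. It embeds in a connected sum of copies of $\overline{\mathbb{CP}}^2$: repeated blow-ups give a chain with weights −2, …, −2, −1, and further blow-ups lower the weights as needed.

Delete the interior of the ball h′ from that connected sum. What remains is a blown-up 4-ball containing Q, whose boundary contains the neighbourhood νγ as an unknotted solid torus. Hence Q embeds in a blow-up of Q_f, with νγ going to τ. Use this identification of νγ with τ to frame γ, and construct M from this one knot.

Suppose the action of C on M were smoothly linear. Then the copy of K in M/C would lie in the quotient of a large invariant ball, whose boundary is a lens space. Resolve the cone point and discard the other implants. Then K is enclosed in W_k ∪ Q for some k, and hence in a blow-up of W_k ∪ Q_f. This contradicts (5). ∎
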